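\documentclass[a4paper,twoside]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{lab}[prop]{}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\renewcommand{\subset}{\subseteq}
\renewcommand{\epsilon}{\varepsilon}

\newcommand{\C}{{\mathbb{C}}}
\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The level of real affine algebras}
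\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider finitely generated algebras of dimension at most $d$ over a
real closed field that have no real points, and let $s(d)$ be the
largest number of squares needed to represent $-1$ in such an algebra.
Theorems of Dai--Lam--Peng and Mah\'e give
$d+1\le s(d)\le2^{d+1}+d-1$. We prove $s(d)\le5d+2$, so that $s(d)$
grows linearly. Singularities and nilpotent elements are allowed. As a
consequence, each sum of squares in the real Nullstellensatz or in the
Positivstellensatz can be chosen with at most $5d+2$ summands,
regardless of the number and the degrees of the polynomials involved.
\end{abstract}

\maketitle


\section*{Introduction}

A system of real polynomial equations has no real solution if and only
if $-1$ is a sum of squares modulo the equations. This is the weak
form of the real Nullstellensatz. The least number of squares in such
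an identity is the \emph{level} $s(A)$ of the algebra $A$ defined by
the system. Using the Borsuk--Ulam theorem, Dai, Lam and Peng
\cite{dlp} showed in 1980 that every positive integer occurs as a
level. Their example of level $d+1$ has dimension~$d$.

One is thus led to ask how large the level can be in a given
dimension. Fix a real closed field $R$, and let $s(d)$ be the supremum
of $s(A)$ over all finitely generated $R$-algebras $A$ of dimension
$\le d$ without real points. For function fields in $d$ variables,
Pfister \cite{pf} had obtained the bound $2^d$, by an argument that
depends on the use of denominators. Mah\'e proved that $s(d)$ is
finite \cite{m1}, and later that $s(d)\le2^{d+1}+d-1$ \cite{m2}. We
know of no published upper bound that is less than exponential.

Our main result (Theorem \ref{main}) determines the order of growth:
$$d+1\ \le\ s(d)\ \le\ 5d+2\qquad(d\ge1).$$
It implies that $5d+2$ summands suffice for each sum of squares in the
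Positivstellensatz on a variety of dimension $d$. It also implies that
a strictly positive regular function on such a variety is a sum of
$O(d)$ squares of regular functions.

A linear bound for fields does not give this result by the usual
induction on the dimension, since that induction adds up the
contributions of $d+1$ strata (see \ref{naive}). We use the same
squares on all of $\Spec(A)$ instead. Near any given point, we map
$\Spec(A)$ to a smooth double cover of an open subset of affine
$(2d+1)$-space. The cover is chosen in such a way that a norm argument
bounds the level of its function field by $4d$. From this we deduce
that the sum of $5d+2$ squares has Witt index at least $d+2$ over
every local ring of $A$. An index of this size allows local isotropic
vectors to be patched, with no further squares.

Section~\ref{secreview} collects the known bounds and the facts on
quadratic forms that we need. The norm argument is given in
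Section~\ref{sectorus}, and is applied to local rings in
Section~\ref{seclocal}. Section~\ref{secpatch} contains the patching
and the proof of the main theorem. The consequences for positive
polynomials are drawn in Section~\ref{secappl}.


\section{Known bounds and preliminaries}\label{secreview}

\begin{lab}
Throughout, $R$ is a real closed field and $d\ge1$ is an integer.
Rings are commutative and contain $\frac12$. An \emph{affine algebra}
over a field is a finitely generated algebra, not necessarily reduced,
and dimension means Krull dimension. If $A$ is an affine $R$-algebra
and $V=\Spec(A)$, then $V(R)$ is empty if and only if $-1$ is a sum of
squares in $A$ (\cite{bcr}, Chapter~4). In this case we say that $A$
has \emph{no real points}, and put
$$s(A)\>=\>\min\bigl\{n\colon-1=a_1^2+\cdots+a_n^2\text{ for some }
a_1,\dots,a_n\in A\bigr\}.$$
\end{lab}

\begin{lab}\label{lower}
The $d$-dimensional algebra
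$$R[x_1,\dots,x_{d+1}]\big/(1+x_1^2+\cdots+x_{d+1}^2)$$
has level $d+1$. This is proved in \cite{dlp} for $R=\R$, and follows
for every $R$ by Tarski's principle. Hence $s(d)\ge d+1$. The
underlying relation between levels and equivariant maps to spheres is
developed by Dai and Lam in \cite{dl}.
\end{lab}

\begin{lab}\label{naive}
A nonreal field of transcendence degree $d$ over $R$ has level at most
$2^d$ \cite{pf}. Pfister's bounds have been improved for polynomials
of low degree by Benoist \cite{be}. There is a simple way of passing
from fields to rings. Assume that $-h^2$ is a sum of $n$ squares in
$A$, and that $1+\sigma=hk$ where $\sigma$ is a sum of $n'$ squares.
Then
$$-1\>=\>2\sigma+\sigma^2-h^2k^2$$
is a sum of $n+n'+1$ squares. By repeating this step one obtains a
bound for $s(d)$ that is roughly the sum of the bounds for fields in
dimensions $0,\dots,d$. For exponential bounds the loss is only a
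constant factor, but a linear bound turns into a quadratic one. The
best general estimate that we know from the literature is Mah\'e's
inequality $s(d)\le2^{d+1}+d-1$ \cite{m2}.
\end{lab}

\begin{lab}\label{facts}
By a \emph{form} over a ring $A$ we mean a quadratic form
$q(v)=v^{\top}Gv$ on a free module $A^N$, where $G$ is an invertible
symmetric matrix. Its orthogonal group over an $A$-algebra $B$ is
written $O(q,B)$. We denote diagonal forms by $\qf{a_1,\dots,a_N}$,
the orthogonal sum of $n$ copies of $q$ by $nq$, and the hyperbolic
plane $\qf{1,-1}$ by $H$. A unit $a$ is a \emph{similarity factor} of
$q$ if $aq\cong q$. The similarity factors form a group that contains
the squares of all units. We shall use the following results.
\begin{itemize}
\item[(a)]
(Pfister) If the form $2^k\qf1$ is isotropic over a field, then it is
hyperbolic (\cite{lam}, X.1.7).
\item[(b)]
(Scharlau's norm principle) Let $L/K$ be a finite field extension and
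$q$ a form over $K$. If $a$ is a similarity factor of $q$ over $L$,
then $N_{L/K}(a)$ is a similarity factor of $q$ over $K$ (\cite{lam},
VII.4.3).
\item[(c)]
Witt cancellation holds for forms over a local ring (\cite{mh},
I.4.4).
\item[(d)]
(Ojanguren) Let $B$ be a local ring of a smooth irreducible variety
over a field, and let $K$ be its field of fractions. Then the map of
Witt rings $W(B)\to W(K)$ is injective (\cite{o1}, see also
\cite{op}).
\end{itemize}
\end{lab}

\begin{lab}\label{reduction}
Any real closed field $R$ embeds into a real closed field $R'$ that
contains $\R$, for instance into an ultrapower of $\R$. Let $A$ be an
affine $R$-algebra, and assume that $a\in A$ is a sum of $N$ squares
in $A\otimes_RR'$. Expand the summands in an $R$-basis of $A$. Their
coefficients solve a finite system of polynomial equations over $R$.
By Tarski's principle the system has a solution in $R$, so $a$ is a
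sum of $N$ squares in $A$. For proving the main theorem we may
therefore assume $\R\subset R$.

We make this assumption in Sections \ref{sectorus} and \ref{seclocal}.
Let $\cO$ be the convex hull of $\R$ in $R$. This is a valuation ring
of $R$ with residue field $\R$. Its maximal ideal is denoted $\fm$. In
the case $R=\R$ we simply have $\cO=\R$ and $\fm=0$.
\end{lab}


\section{Definite functions on a torus}\label{sectorus}

\begin{lab}
For $m\ge1$ let $w_m=\prod_{j=1}^m(1+t_j^2)$. Let $\cT_m$ be the
subring of $R(t_1,\dots,t_m)$ consisting of the fractions
$$f\>=\>\frac p{w_m^e},\qquad e\ge0,\quad p\in\cO[t_1,\dots,t_m],\quad
\deg_{t_j}(p)\le2e\ \text{ for all }j.$$
Reducing the coefficients of $p$ modulo $\fm$, we get a continuous
real function $\ol f$ on the compact torus $Y_m=\P^1(\R)^m$. The map
$f\mapsto\ol f$ is a ring homomorphism. Its image contains $\R$ and
the functions $1/(1+t_j^2)$ and $t_j/(1+t_j^2)$, and so is dense in
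$C(Y_m,\R)$ by the Stone--Weierstrass theorem. We call $f$
\emph{definite} if $\ol f>0$ on all of $Y_m$.
\end{lab}

One variable can be eliminated from a definite function at the price
of two squares:

\begin{prop}\label{step}
Let $m\ge2$ and let $f\in\cT_m$ be definite. There exist a definite
$v\in\cT_{m-1}$ and $x_1,x_2,y_1,y_2\in R(t_1,\dots,t_m)$ with
$$f\cdot(y_1^2+y_2^2)\>=\>v+x_1^2+x_2^2.$$
\end{prop}

The classical way of writing a positive polynomial in one variable as
a sum of two squares is to select its roots in the upper half plane.
This selection is not rational in the parameters. We construct an
algebraic function that detects it by a sign, and let $v$ be the
negative of its norm.

\begin{proof}
Write $t=t_m$ and $F=R(t_1,\dots,t_{m-1})$. For some $e\ge1$ we have
$$(1+t^2)^ef\>=\>P\>=\>a_0t^{2e}+a_1t^{2e-1}+\cdots+a_{2e}$$
with $a_\nu\in\cT_{m-1}$. For $\eta\in Y_{m-1}$ let
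$P_\eta=\sum_\nu\ol{a_\nu}(\eta)\,t^{2e-\nu}\in\R[t]$. Since $f$ is
definite, $P_\eta$ has no real root, and its leading coefficient
$\ol{a_0}(\eta)=\ol f(\eta,\infty)$ is positive.

Let $z_1,\dots,z_{2e}$ be the roots of $P$ in an algebraic closure
$F^{\mathrm a}$ of $F$, listed with multiplicities, and let
$i=\sqrt{-1}$. Let $\Omega$ be the set of pairs $(I,\lambda)$ with
$I\subset\{1,\dots,2e\}$, $|I|=e$, and $\lambda\in F^{\mathrm a}$,
$\lambda^2=a_0$. Put
$$\theta(I,\lambda)\>=\>\lambda-i\Bigl(\sum_{\nu\in I}z_\nu-
\sum_{\nu\notin I}z_\nu\Bigr),\qquad
\chi(T)\>=\>\prod_{\omega\in\Omega}\bigl(T-\theta(\omega)\bigr).$$
As a formal expression, $\chi$ is symmetric in the $z_\nu$ and is
invariant under $\lambda\mapsto-\lambda$. It is also invariant under
$i\mapsto-i$, as one sees by replacing $I$ with its complement $I^c$.
So the coefficients of $\chi$ are universal integer polynomials in
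$a_0$ and the $a_\nu/a_0$. Their values at $\eta$ are the coefficients
of the polynomial $\chi_\eta\in\R[T]$ that is formed from $P_\eta$ in
the same way.

For the roots $z_\nu$ of $P_\eta$ and for
$\lambda=\pm\ol{a_0}(\eta)^{1/2}$ we have
$$\re\theta(I,\lambda)\>=\>\lambda+\sum_{\nu\in I}\im z_\nu-
\sum_{\nu\notin I}\im z_\nu.$$
This is maximal for exactly one pair, namely for $\lambda>0$ and
$I=\{\nu\colon\im z_\nu>0\}$. For this pair $\theta(I,\lambda)$ is
real, since the roots come in conjugate pairs. Therefore $\chi_\eta$
has a simple real root $\rho_1(\eta)$ that exceeds the maximum
$\rho_2(\eta)$ of the real parts of its other roots. Both $\rho_1$ and
$\rho_2$ are continuous on $Y_{m-1}$, by continuity of roots. So there
is $c\in\cT_{m-1}$ with $\rho_2<\ol c<\rho_1$. The monic real
polynomial $\chi_\eta$ has exactly one root in
$[\,\ol c(\eta),\infty)$, namely the simple root
$\rho_1(\eta)>\ol c(\eta)$. Thus $\chi_\eta(\ol c(\eta))<0$ for all
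$\eta$. For large $k$ it follows that
$$v\>:=\>-a_0^{2k}\,\chi(c)$$
lies in $\cT_{m-1}$ and is definite. In particular $\chi(c)\ne0$.

We claim that $\chi(c)$ is a similarity factor of the form
$q=\qf{1,1,-P,-P}$ over $F(t)$. Let $\Gamma=\Gal(F^{\mathrm a}/F)$.
By treating the irreducible factors of $P$ separately, we can let
$\Gamma$ act on $\{1,\dots,2e\}$ in such a way that
$z_{\gamma\nu}=\gamma(z_\nu)$. Define an action on $\Omega$ by
$$\gamma(I,\lambda)\>=\>\begin{cases}(\gamma I,\,\gamma\lambda)&
\text{if }\gamma(i)=i,\\((\gamma I)^c,\,\gamma\lambda)&\text{if }
\gamma(i)=-i.\end{cases}$$
Then $\theta\colon\Omega\to F^{\mathrm a}$ is equivariant. Let
$\omega=(I,\lambda)\in\Omega$, and let $E$ be the fixed field of its
stabilizer. We have $\theta(\omega)\in E$, and the orbit of $\omega$
contributes the factor $N_{E/F}(c-\theta(\omega))$ to $\chi(c)$. Put
$g=\prod_{\nu\in I}(t-z_\nu)$ and $h=\prod_{\nu\notin I}(t-z_\nu)$. An
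element of the stabilizer fixes $\lambda$. It either fixes each of
$i$, $g$, $h$, or it changes the sign of $i$ and interchanges $g$ and
$h$. Hence
$$P\>=\>\Bigl(\lambda\,\frac{g+h}2\Bigr)^2+
\Bigl(\lambda\,\frac{g-h}{2i}\Bigr)^2$$
is a representation by two squares in $E[t]$. So $q$ is hyperbolic
over $E(t)$, and every element of $E(t)^*$ is a similarity factor of
it. By \ref{facts}(b), applied to $E(t)/F(t)$, the norm
$N_{E/F}(c-\theta(\omega))$ is a similarity factor of $q$ over $F(t)$.
The claim follows by multiplying over all orbits.

Thus $-v$ is a similarity factor of $q$. Since $q$ represents $1$, it
represents $-v$, say $-v=x_1^2+x_2^2-P(x_3^2+x_4^2)$. It remains to
write $(1+t^2)^e(x_3^2+x_4^2)$ in the form $y_1^2+y_2^2$.
\end{proof}

\begin{cor}\label{definite}
For $m\ge1$, every definite $f\in\cT_m$ is a sum of $2m$ squares in
$R(t_1,\dots,t_m)$.
\end{cor}

\begin{proof}
Let $m=1$ and $\tau\in R$. Then $f(\tau)$ lies in $\cO$, and its
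residue is the value of $\ol f$ at the point of $\P^1(\R)$ to which
$\tau$ specializes. So $f$ is positive on $R$, and is therefore a sum
of two squares.

For $m\ge2$ apply Proposition \ref{step}. By induction,
$v+x_1^2+x_2^2$ is a sum of $2m$ squares. It is nonzero since $v\ne0$
and the field is real, and so $y_1^2+y_2^2\ne0$. Now use that the sums
of $2m$ squares are stable under multiplication by sums of two
squares.
\end{proof}


\section{Local rings}\label{seclocal}

\begin{lab}\label{setup}
In this section $A$ is an affine $R$-algebra of dimension $\le d$
without real points, and $\fp$ is a prime ideal of $A$. We put
$m=2d+1$, and let $n(d)$ be the largest power of $2$ that does not
exceed $4d$. Since $2n(d)$ is a multiple of $4$ and is larger than
$4d$, we have
\begin{equation}\label{nd}
2d+2\>\le\>n(d)\>\le\>4d.
\end{equation}
\end{lab}

\begin{prop}\label{value}
There exist a polynomial $u\in\cO[t_1,\dots,t_m]$ and elements
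$b_1,\dots,b_m\in A_\fp$ such that $u(b_1,\dots,b_m)=-1$, and such
that $u/w_m^e$ is a definite element of $\cT_m$ for some $e$.
\end{prop}

\begin{proof}
Choose $a=(a_0,\dots,a_M)\in A^{M+1}$ with $a_0=1$ and
$\sum_\nu a_\nu^2=0$. Let $J\subset\cO[x_0,\dots,x_M]$ be the ideal
generated by the homogeneous polynomials that vanish at $a$, and let
$S=\bigoplus_kS_k$ be the quotient ring. Evaluation at $a$ embeds
$S_k$ into $A$. So $S_k$ is a finitely generated torsion free module
over the valuation ring $\cO$, and hence is free. Its rank is the
dimension of the $R$-span of the monomials of degree $\le k$ in
$a_1,\dots,a_M$. This dimension is $O(k^d)$, by Noether normalization
for $A$. It follows that
$$X\>=\>\Proj(S/\fm S)\>\subset\>\P^M_\R$$
has dimension $\le d$. Since $X$ lies on the quadric
$\sum_\nu x_\nu^2=0$, it has no real point.

We choose linear forms $l_j,\,l'_j\in\R[x_0,\dots,x_M]$
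($j=1,\dots,m$) with the following properties:
\begin{itemize}
\item[(1)]
for every $\xi\in X(\C)$ there is an index $j$ with
$\im\bigl(l_j(\xi)\,\ol{l'_j(\xi)}\bigr)\ne0$, where the bar is
complex conjugation;
\item[(2)]
$l'_j(a)\notin\fp$ for all $j$.
\end{itemize}
To see that this is possible, note that
$(l,l')\mapsto\im\bigl(l(\xi)\ol{l'(\xi)}\bigr)$ is a nonzero real
bilinear form whenever $\xi$ is not real. So the tuples for which (1)
fails at a given $\xi$ form a set of codimension $\ge m$. The
semi-algebraic set $X(\C)$ has dimension $\le2d<m$. Therefore (1)
fails only on a semi-algebraic set of positive codimension. Condition
(2) excludes finitely many proper linear subspaces, since $a_0=1$.

Let $(y_j:y'_j)$ be coordinates on the $j$-th factor of
$(\P^1)^m_\cO$. Let $Z$ be the closed subscheme of
$\P^M_\cO\times_\cO(\P^1)^m_\cO$ defined by $J$ and by the equations
$$y'_j\,l_j(x)\>=\>y_j\,l'_j(x)\qquad(j=1,\dots,m).$$
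Its image $Z'$ in $(\P^1)^m_\cO$ is closed, since $\P^M$ is proper. We
regard $Y_m$ as the set of real points of the special fibre of
$(\P^1)^m_\cO$. If a complex point $(\xi,\eta)$ of $Z$ lies over
$\eta\in Y_m$, then $\xi\in X(\C)$, and each pair
$(l_j(\xi),l'_j(\xi))$ is a complex multiple of a real vector. This
contradicts~(1). Hence $Z'\cap Y_m=\varnothing$.

For every $\eta\in Y_m$ there is therefore a multihomogeneous
polynomial over $\cO$, of the same positive degree in each pair of
variables, that vanishes on $Z'$ but not at $\eta$. Since $Y_m$ is
compact, finitely many of these, say $G_1,\dots,G_r$, have no common
zero on $Y_m$. Let $g_\mu\in\cO[t_1,\dots,t_m]$ be obtained from
$G_\mu$ by setting $(y_j,y'_j)=(t_j,1)$, and put
$b_j=l_j(a)/l'_j(a)\in A_\fp$. Together with the points $(b_j:1)$, the
tuple $a$ defines a morphism $\Spec(A_\fp)\to Z$. So every $g_\mu(b)$
is nilpotent. After replacing the $G_\mu$ by suitable powers, we may
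assume that they have a common multidegree $(e,\dots,e)$ and that
$g_\mu(b)=0$ for all~$\mu$.

The element $(g_1^2+\cdots+g_r^2)/w_m^e$ of $\cT_m$ is definite, and
$1/w_m^e\le1$ on $Y_m$. So
$$u\>=\>C\,(g_1^2+\cdots+g_r^2)-1$$
has the desired properties when $C\in\R$ is large.
\end{proof}

\begin{thm}\label{local}
Let $n=n(d)$. Then $n\qf1\cong n\qf{-1}$ over $A_\fp$.
\end{thm}

\begin{proof}
Take $u$ and $b$ as in Proposition \ref{value}. Since $w_m^e$ is a sum
of two squares, Corollary \ref{definite} shows that $u$ is a nonzero
sum of $2m$ squares in $R(t_1,\dots,t_m)$. In particular $-u$ is not a
square in this field. Hence
$$D\>=\>R[t_1,\dots,t_m,z,z^{-1}]\big/(z^2+u)$$
is a domain. It is \'etale over $R[t_1,\dots,t_m]$, and so is smooth
over $R$. The relation $z^2+u=0$ shows that $(2m+1)\qf1$ is isotropic
over the field of fractions $K$ of $D$. By \eqref{nd} we have
$2m+1=4d+3\le2n$. So $2n\qf1$ is hyperbolic over $K$, by
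\ref{facts}(a).

Sending $t_j\mapsto b_j$ and $z\mapsto1$ defines a homomorphism
$D\to A_\fp$. It extends to the localization $B$ of $D$ at the
preimage of $\fp A_\fp$. By \ref{facts}(d), the class of $2n\qf1$ in
$W(B)$ is zero. Cancellation \ref{facts}(c) gives first
$2n\qf1\cong nH$ and then $n\qf1\cong n\qf{-1}$ over $B$. Now extend
scalars to $A_\fp$.
\end{proof}


\section{Patching isotropic vectors}\label{secpatch}

\begin{lab}
In this section $k$ is an infinite field of characteristic $\ne2$. A
vector over a ring is \emph{unimodular} if its coordinates generate
the unit ideal. For a form $q$ over a ring $B$ let
$$O^0(q,B)\>=\>\bigl\{\alpha(1)\colon\alpha\in O(q,B[T]),\
\alpha(0)=1\bigr\},$$
a subgroup of $O(q,B)$.

The next result is a quadratic analogue of Serre's splitting theorem.
For results of this type see Ojanguren \cite{o2}. We give a full proof
of the version that we need. Its two ingredients are classical: a
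transitivity argument in the stable range, as in Bass \cite{ba} and
Roy \cite{ro}, and Quillen's factorization of automorphisms \cite{qu}.
\end{lab}

\begin{prop}\label{split}
Let $A$ be an affine $k$-algebra of dimension $\le d$, and let $q$ be
a form over $A$. Assume that $(d+2)H$ is an orthogonal summand of $q$
over $A_\fp$, for every maximal ideal $\fp$. Then $q$ has a unimodular
isotropic vector over $A$.
\end{prop}

\begin{lem}\label{trans}
Let $B$ be an affine $k$-algebra of dimension $\le d$, and let
$q=rH\perp q_0$ be a form over $B$ with $r\ge d+2$. Then $O^0(q,B)$
acts transitively on the unimodular isotropic vectors of $q$.
\end{lem}

\begin{proof}
Choose coordinates with $q(x,y,z)=2x^\top y+z^\top Gz$, where
$x,\,y\in B^r$ and $z\in B^l$. For an alternating $r\times r$ matrix
$S$ and an $r\times l$ matrix $M$, the map
\begin{equation}\label{eichler}
(x,y,z)\>\mapsto\>\bigl(x+Sy+MGz-\tfrac12MGM^\top y,\ y,\ z-M^\top y
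\bigr)
\end{equation}
is an isometry. Replacing $(S,M)$ by $(TS,TM)$ we see that it lies in
$O^0(q,B)$. The same holds with the roles of $x$ and $y$ exchanged.
Also, $O^0(q,B)$ contains $(x,y,z)\mapsto(Ex,(E^\top)^{-1}y,z)$ for
every elementary matrix $E$. Given a unimodular isotropic vector
$(x,y,z)$, we use these maps to move it to $(e_1,0,0)$.

Let $x'$ denote the first component on the right of \eqref{eichler},
and let $\xi$ be a point of $\Spec(B)$ with values in an algebraic
closure of $k$. The constant pairs $(S,M)$ with $x'(\xi)=0$ form a set
of codimension $\ge r-1$ in the space of all pairs. Indeed, if
$y(\xi)\ne0$ then $S\mapsto Sy(\xi)$ has rank $r-1$. If $y(\xi)=0$ and
$z(\xi)\ne0$ then $M\mapsto MG(\xi)z(\xi)$ has rank $r$. In the
remaining case $x'(\xi)=x(\xi)\ne0$. Since $r-1>d$, the union of these
sets over all $\xi$ is not Zariski dense. As $k$ is infinite, some
pair $(S,M)$ over $k$ makes $x'$ unimodular. So we may assume that $x$
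is unimodular.

By the same dimension count, there are $c_1,\dots,c_{r-1}\in k$ such
that the $r-1$ elements $x_j+c_jx_r$ generate the unit ideal.
Elementary operations then allow us to make $x_r=1$, and finally
$x=e_1$.

Now use \eqref{eichler} with $x$ and $y$ exchanged. The choice $S=0$,
$M=e_1z^\top$ leads to a vector $(e_1,y',0)$, and $y'_1=0$ since this
vector is isotropic. The choice $M=0$, $S=e_1y'^\top-y'e_1^\top$ takes
it to $(e_1,0,0)$.
\end{proof}

\begin{lem}\label{quillen}
(Quillen)
Let $q$ be a form over a ring $A$, and let $f,\,g\in A$ generate the
unit ideal. Every element of $O^0(q,A_{fg})$ is a product
$\gamma\beta$, where $\beta$ comes from $O(q,A_f)$ and $\gamma$ comes
from $O(q,A_g)$.
\end{lem}

\begin{proof}
Let $G$ be the matrix of $q$, let $C$ be an $A$-algebra, and let
$\delta\in O(q,C_g[U])$ with $\delta(0)=1$. We first show that
$\delta(g^nU)$ comes from $O(q,C[U])$ for all large $n$. For suitable
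$n_0$, the matrix $\delta(g^{n_0}U)$ lifts to a matrix $\delta_1$ over
$C[U]$ with $\delta_1(0)=1$. The entries of
$\delta_1^\top G\delta_1-G$ have no constant term and are annihilated
by a power of $g$. So they vanish after substituting $g^{n_1}U$ for
$U$, for all large $n_1$.

Let $\alpha\in O(q,A_{fg}[T])$ with $\alpha(0)=1$, and apply this to
$\delta=\alpha(T+U)\alpha(T)^{-1}$. We find $n$ such that
$\alpha(T+g^nU)\alpha(T)^{-1}$ comes from $O(q,A_f[T,U])$, and
$\alpha(T+f^nU)\alpha(T)^{-1}$ comes from $O(q,A_g[T,U])$. Write
$1=ag^n+bf^n$ with $a,\,b\in A$. Substitute $(T,U)=(0,a)$ in the first
matrix and $(T,U)=(ag^n,b)$ in the second. This gives
$\beta=\alpha(ag^n)$ and $\gamma=\alpha(1)\alpha(ag^n)^{-1}$, and
$\gamma\beta=\alpha(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Call $g\in A$ \emph{good} if $q\cong(d+2)H\perp q_0$ over $A_g$, for
some form $q_0$ over $A_g$. By assumption, no maximal ideal contains
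all good elements. Since multiples of good elements are good, we can
write $1=g_1+\cdots+g_l$ with all $g_j$ good. Put
$f_j=g_1+\cdots+g_j$. We show by induction on $j$ that $q$ has a
unimodular isotropic vector over $A_{f_j}$. For $j=l$ this is the
assertion.

The case $j=1$ is clear. Let $j\ge2$, and write $A'=A_{f_j}$,
$f=f_{j-1}$ and $g=g_j$. Then $f$ and $g$ generate the unit ideal of
$A'$. There is a unimodular isotropic vector $v$ over $A'_f$ by
induction, and there is one, say $v'$, over $A'_g$ since $g$ is good.
Lemma \ref{trans} applies to the affine algebra $A'_{fg}$. Combining
it with Lemma \ref{quillen}, we find $\beta\in O(q,A'_f)$ and
$\gamma\in O(q,A'_g)$ such that $\gamma\beta v=v'$ over $A'_{fg}$. The
vectors $\beta v$ and $\gamma^{-1}v'$ therefore glue to a vector over
$A'$. It is unimodular and isotropic, since both properties are local.
\end{proof}

We can now prove the main result. Recall that $n(d)$ is the largest
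power of $2$ that does not exceed $4d$.

\begin{thm}\label{main}
Let $R$ be a real closed field, and let $A$ be an affine $R$-algebra
of dimension $\le d$ without real points. Then every element of $A$ is
a sum of $n(d)+d+2$ squares in $A$. In particular,
$$d+1\>\le\>s(d)\>\le\>5d+2.$$
\end{thm}

\begin{proof}
By \ref{reduction} we may assume $\R\subset R$. Let $n=n(d)$, let
$N=n+d+2$, and let $q=N\qf1$. By \eqref{nd} we have $n\ge d+2$ and
$N\le5d+2$. Theorem \ref{local} shows that
$$q\>\cong\>n\qf{-1}\perp(d+2)\qf1\>\cong\>(d+2)H\perp(n-d-2)\qf{-1}$$
over every local ring of $A$. By Proposition \ref{split} there is a
unimodular $v\in A^N$ with $q(v)=0$. Choose $w\in A^N$ with
$v^\top w=1$. Then $q(w+av)=q(w)+2a$ for all $a\in A$, so $q$
represents every element of $A$. For the lower bound see \ref{lower}.
\end{proof}


\section{The number of squares in the Positivstellensatz}
\label{secappl}

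\begin{lab}
Let $A$ be any affine $R$-algebra of dimension $\le d$, and let
$V=\Spec(A)$. We write $\Sigma$ for the set of sums of $5d+2$ squares
in $A$. The Positivstellensatz of Krivine and Stengle (\cite{st},
\cite{bcr} Section 4.4) holds with coefficients in $\Sigma$:
\end{lab}

\begin{thm}\label{psatz}
Let $g_1,\dots,g_r,\,h\in A$, and assume that the system
$g_1\ge0,\dots,g_r\ge0$, $h\ne0$ has no solution in $V(R)$. Then there
is an identity
$$h^{2k}+\sum_{I\subset\{1,\dots,r\}}\sigma_I\prod_{j\in I}g_j\>=\>0$$
with $k\ge0$ and with $\sigma_I\in\Sigma$ for all $I$.
\end{thm}

\begin{proof}
The algebra $B=A_h[z_1,\dots,z_r]/(z_1^2-g_1,\dots,z_r^2-g_r)$ has
dimension $\le d$ and has no real points. It is free over $A_h$ on the
monomials $z_I=\prod_{j\in I}z_j$. By Theorem \ref{main} we can write
$-1=\sum_{\nu=1}^{5d+2}\bigl(\sum_Ia_{\nu I}z_I\bigr)^2$ with
$a_{\nu I}\in A_h$. Comparing coefficients of $z_\varnothing$ gives
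$$1+\sum_I\Bigl(\sum_\nu a_{\nu I}^2\Bigr)\prod_{j\in I}g_j\>=\>0$$
in $A_h$. Multiply this by a large even power of $h$.
\end{proof}

\begin{cor}\label{special}
Let $f\in A$.
\begin{itemize}
\item[(a)]
If $f=0$ on $V(R)$ then $f^{2k}+\sigma=0$ for some $k\ge0$ and
$\sigma\in\Sigma$.
\item[(b)]
If $f>0$ on $V(R)$ then $\sigma f=1+\tau$ for some
$\sigma,\,\tau\in\Sigma$.
\item[(c)]
If $f\ge0$ on $V(R)$ then $\sigma f=f^{2k}+\tau$ for some $k\ge0$ and
$\sigma,\,\tau\in\Sigma$.
\qed
\end{itemize}
\end{cor}

The multiplier $\sigma$ can be replaced by a square, while keeping
control of its real zeros. For this we use Pfister's matrices for the
multiplication of sums of $2^j$ squares, after arranging that their
denominators have no real zeros.

\begin{cor}\label{regular}
Let $f\in A$ be nonnegative on $V(R)$. There is $h\in A$, all of whose
zeros in $V(R)$ are zeros of $f$, such that $h^2f$ is a sum of fewer
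than $20d+8$ squares in $A$. In particular, a strictly positive
regular function on $V(R)$ is a sum of fewer than $20d+8$ squares of
regular functions.
\end{cor}

\begin{proof}
Let $U=\{\xi\in V(R)\colon f(\xi)\ne0\}$, and let $B$ be the
localization of $A$ at the set of elements without zeros on $U$. An
element of $B$ without zeros on $U$ is a unit. Put $N=5d+2$, and let
$n$ be the power of $2$ with $N\le n<2N$. It suffices to show that $f$
is a sum of $2n$ squares in $B$.

Since $f$ is a unit of $B$, Corollary \ref{special}(c) gives an
identity $f\sum_{\nu=1}^ny_\nu^2=1+\sum_{\nu=1}^Nx_\nu^2$ in $B$. Put
$$\epsilon\>=\>\frac1{\sqrt n\,(1+f^2)},\qquad
\sigma\>=\>\sum_{\nu=1}^n(\epsilon^2+y_\nu^2).$$
The polynomial $(1+T^2)^2+T$ is positive on $R$, and so is a sum of
two squares. Therefore
$$\sigma f\>=\>\sum_{\nu=1}^Nx_\nu^2+\frac{(1+f^2)^2+f}{(1+f^2)^2}$$
is a sum of $N+2\le2n$ squares, say $\sigma f=x^\top x$ with
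$x\in B^{2n}$.

Let $M_1,\,M_2$ be square matrices of equal size with
$M_jM_j^\top=\sigma_jI$, where $\sigma_1,\,\sigma_2$ are units. Then
$$M\>=\>\begin{pmatrix}M_1&M_2\\-\sigma_1^{-1}M_1^\top M_2^\top M_1&
M_1^\top\end{pmatrix}$$
satisfies $MM^\top=(\sigma_1+\sigma_2)I$. Start with the $n$ matrices
$\bigl(\begin{smallmatrix}\epsilon&y_\nu\\-y_\nu&\epsilon
\end{smallmatrix}\bigr)$ and combine them repeatedly in pairs. This is
possible since every nonempty sum of elements $\epsilon^2+y_\nu^2$ is
a unit of $B$. We obtain a matrix $M$ of size $2n$ with
$MM^\top=\sigma I$. The vector $w=\sigma^{-1}M^\top x$ then satisfies
$w^\top w=f$.

For the last assertion, write the function as $f/g^2$ with $f,\,g\in
A$ and $g$ without real zeros.
\end{proof}

\begin{rem}
The bound in Corollary \ref{regular} has the right order, since
$1+x_1^2+\cdots+x_d^2$ is not a sum of $d$ squares of rational
functions \cite{ca}. For strictly positive regular functions, the
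bounds in \cite{m2} are exponential in $d$. The multipliers in
Corollaries \ref{special} and \ref{regular} cannot be omitted, even
when $f$ is a sum of squares in $A$, since sums of squares in $R[x,y]$
have unbounded length \cite{cdlr}.
\end{rem}

\begin{rem}
For $d=2^k-1$ we have $n(d)=2d+2$, and Theorem \ref{main} gives
$s(d)\le3d+4$. We have not determined the exact value of $s(d)$, and
we do not know whether $s(d)/d$ converges for $d\to\infty$.
\end{rem}


\end{document}
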